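\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\m}{\mathcal M}
\newcommand{\dd}{\mathcal D}
\newcommand{\ii}{\mathcal I}
\newcommand{\eps}{\varepsilon}
\newcommand{\var}{\operatorname{var}}
\newcommand{\Id}{\mathrm{Id}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Wave maps on $\R^{1+1}$]{Global well-posedness of wave maps on $\R^{1+1}$ down to the critical regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that wave maps from $\R^{1+1}$ into any manifold of bounded geometry are globally well-posed for large data in $H^s$, $1/2<s<1$. Keel and Tao obtained this for spheres and $s>3/4$. For compact targets we give an explicit polynomial bound on the growth of the norm. These results follow from a large data global existence and scattering theory in a conformally invariant space of $U^2$ type, which contains both $L^{1,1}$ and the critical Besov space $\dot B^{1/2}_{2,1}$. For $s<1/2$ we show that the solution map is discontinuous whenever the target is not flat.
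\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\m$ be a smooth, connected, complete Riemannian manifold of \emph{bounded geometry}: the injectivity radius is positive, and the curvature tensor and each of its covariant derivatives are bounded. All compact manifolds without boundary qualify, as do Euclidean and hyperbolic spaces. We realize $\m$ isometrically as a closed submanifold of some $\R^m$ containing the origin (see \cite{muller} for this form of Nash's theorem). Let $\Pi(p)$ be the orthogonal projection onto $T_p\m$, extended to a smooth function from $\R^m$ to the symmetric matrices.

In the null coordinates $u=x+t$, $v=x-t$, a smooth map $\phi:\R^{1+1}\to\m$ is a wave map if $\Pi(\phi)\phi_{uv}=0$. Writing $S(p)(\xi,\zeta)=(d\Pi(p)\zeta)\xi$ and $\phi[t]=(\phi(t),\phi_t(t))$, we arrive at the Cauchy problem
\begin{equation}\label{wm}
\phi_{uv}=S(\phi)(\phi_u,\phi_v),\qquad \phi[0]=(f,g).
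\end{equation}
The data are called \emph{admissible} if $f$ takes values in $\m$ and $\Pi(f)g=g$. Smooth admissible data have a unique global smooth solution \cite{gu,lady}. The critical Sobolev exponent is $s=1/2$.

Machihara, Nakanishi and Tsugawa \cite{mnt} proved local well-posedness in $H^s\times H^{s-1}$ for all $s>1/2$. For $s\ge1$ the solutions are global by conservation of energy. Below the energy norm, Keel and Tao \cite{kt} proved global well-posedness when $s>3/4$ and $\m$ is a sphere. As far as we know this has remained the best result; see for instance the account in \cite{bjr}. Our purpose is to reach the whole subcritical range, for general targets. We do so by solving the problem in a critical space which locally contains every $H^s$, $s>1/2$.

In the following definition $I$ is a compact interval or $\R$. We write
$$\var(w;I)=\sup_{x_0<\dots<x_n\text{ in }I}\Big(\sum_k|w(x_k)-w(x_{k-1})|^2\Big)^{1/2}.$$

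\begin{definition}\label{u-def}
A \emph{test step} on $I$ is a step function $w$ on $\R$ which vanishes outside a compact subset of $I$ and has $\var(w;\R)\le1$. For a continuous function $f$ from $I$ to a Euclidean space, set
$$[f]_I=\sup\Big\{\int w\cdot df:\ w\text{ a test step on }I\Big\},\qquad \|f\|_{U(I)}=\sup_I|f|+[f]_I.$$
The space $U(I)$ is the closure in this norm of the functions with $f'\in L^1(I)$. We let $DU(I)=\{f':f\in U(I)\}$, with norm $\|f'\|_{DU(I)}=[f]_I$, and $\dd(I)=U(I)\times DU(I)$, with the sum of the two norms.

For compact $I,J$, the space $X(I\times J)$ consists of the functions $\sum_nf_n(u)g_n(v)$ with $\sum_n\|f_n\|_{U(I)}\|g_n\|_{U(J)}<\infty$, normed by the infimum of this sum.
\end{definition}

The space $U$ is a version, for continuous functions, of the space $U^2$ of \cite{koch.tataru,hhk}. It contains the space $L^{1,1}$ of functions with integrable derivative, the Besov space $\dot B^{1/2}_{2,1}$, and all continuous functions of finite $p$-variation with $p<2$. On compact intervals it contains $H^s$ and $C^s$ for $s>1/2$. We shall see that both sides of \eqref{wm}, and the Cauchy data, make sense for $\phi\in X$. By a \emph{solution on $I\times I$} we mean an $\m$-valued $\phi\in X(I\times I)$ which satisfies \eqref{wm}. A \emph{global solution} is a map which is a solution on $I\times I$ for every compact $I$.

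\begin{theorem}[Global theory in $H^s$]\label{main}
Let $1/2<s<1$. Every admissible $(f,g)\in H^s\times H^{s-1}$ has a unique global solution $\phi$, and $\phi[\cdot]\in C(\R;H^s\times H^{s-1})$. For each $T$, the solution map into $C([-T,T];H^s\times H^{s-1})$ is Lipschitz on bounded sets of admissible data. Furthermore:
\begin{enumerate}
\item[(i)] If $\m$ is compact, then for every $\delta>0$
\begin{equation}\label{growth}
\|\nabla_{x,t}\phi(t)\|_{H^{s-1}}\le C(1+|t|)^{\frac{1-s}{2s}+\delta},
\end{equation}
where $C$ depends only on $\m$, $s$, $\delta$ and the norm of the data.
\item[(ii)] If the data also lie in $\dd(\R)$, for instance if they have compact support, then $\|\nabla_{x,t}\phi(t)\|_{H^{s-1}}$ is bounded, and there are free waves $\phi^\pm$ such that $\|\nabla_{x,t}(\phi-\phi^\pm)(t)\|_{H^{s-1}}\to0$ as $t\to\pm\infty$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Global theory in the critical space]\label{critical}
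\
\begin{enumerate}
\item[(i)] Let $I$ be compact. Every admissible $(f,g)\in\dd(I)$ has a unique solution on $I\times I$. This solution is a limit in $X(I\times I)$ of smooth wave maps, and is a locally Lipschitz function of the data.
\item[(ii)] For admissible $(f,g)\in\dd(\R)$ the global solution satisfies $\phi[\cdot]\in C_b(\R;\dd(\R))$, and the solution map into this space is locally Lipschitz. There are free waves $\phi^\pm$ such that $\|\phi[t]-\phi^\pm[t]\|_{\dd(\R)}\to0$ as $t\to\pm\infty$.
\end{enumerate}
\end{theorem}

Neither theorem has a smallness hypothesis. The threshold in Theorem \ref{main} is the correct one. At $s=1/2$, Tao \cite{tao.ill} showed for spheres of dimension at least two that solutions with small $\dot B^{1/2}_{2,1}$ data need not persist in $\dot H^{1/2}$ for any positive time. Below $s=1/2$ we have the following.

\begin{theorem}[Failure of continuity]\label{negative}
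Suppose $\m$ is not flat, and let $T>0$. There are smooth, compactly supported, admissible data $(f_n,g_n)$ and $(f,g)$ such that $(f_n,g_n)\to(f,g)$ in $H^s\times H^{s-1}$ and in $C^s\times C^{s-1}$ for all $0<s<1/2$, while the solutions $\phi_n$ do not converge to $\phi$ as distributions on $\{|t|<T\}$.
\end{theorem}

Let us place these results among earlier ones and indicate where the ideas come from.

Theorem \ref{critical} enlarges the class of data in the $L^{1,1}$ theory of \cite{kt}, which was developed further in \cite{bj,bjr}. The ill-posedness in \cite{tao.ill} is traced there to the unboundedness of $(f,g)\mapsto\int f\,dg$ on $\dot B^{1/2}_{2,1}$. This operation is bounded on $U$, and Theorem \ref{critical} shows that critical Besov data of any size do have global solutions, provided they are measured in $U$. In dimensions $n\ge2$, $U^2$ spaces were applied to small data wave maps by Candy and Herr \cite{candy.herr}. Spaces with a product structure in $u$ and $v$ appear in \cite{kt,mnt,bls}, and two-parameter Young integration was applied to the one-dimensional wave equation in \cite{qt}. Our choice of the projective tensor product reduces every multilinear estimate to one variable; see Section \ref{spaces-sec}.

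The main new step is the a priori bound of Section \ref{law-sec}. Pohlmeyer \cite{pohl} observed that smooth wave maps obey
\begin{equation}\label{pohl}
\partial_v|\phi_u|^2=\partial_u|\phi_v|^2=0,
\end{equation}
so that opposite sides of a characteristic rectangle are mapped to curves of equal length. For rough curves we replace length by the $U$ seminorm in normal coordinates. If two adjacent sides have size at most $\eps$, the size increases by only $O(\eps^3)$ across the rectangle. So if the data are cut into $N$ pieces of size $\eps$, the whole $N\times N$ grid of rectangles is under control once $N\eps^2$ is small. For $H^s$ data on a fixed interval, a partition adapted to the data has $N\lesssim\eps^{-1/s}$, and this is where the condition $s>1/2$ appears.

To return from $U$ to $H^s$ we write $\phi_u$ as an orthogonal matrix times its initial value. This integrates the antisymmetric form of the equation which \cite{kt} used for the sphere, and is related to the gauge transform of \cite{tao.gauge} and the modulated waves of \cite{bls}. As in \cite{kt}, scattering is proved by conformal compactification. Theorems \ref{critical} and \ref{main} are proved in Sections \ref{critical-sec} and \ref{main-sec}.

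Bringmann, L\"uhrmann and Staffilani \cite{bls} proved local well-posedness in $C^s\times C^{s-1}$ for $s>1/2$; by Theorem \ref{critical} such data have global solutions. They also showed, for spheres, that the first Picard iterate is unbounded when $s\le1/2$, and asked whether continuous dependence fails. Theorem \ref{negative} answers this for $s<1/2$, though not for $s=1/2$. Its proof, in Section \ref{negative-sec}, uses the small, rapidly traversed circles familiar from the theory of rough paths \cite{lyons}.

We write $a\lesssim b$ for $a\le Cb$. Constants may always depend on $\m$, its embedding, and the exponents, but not on the intervals involved.

\section{The spaces $U$ and $X$}\label{spaces-sec}

Let $V(I)$ be the space of continuous functions with $\|w\|_{V(I)}=\sup_I|w|+\var(w;I)<\infty$. Matrices are measured in the operator norm. Directly from the definition, $[f]_I$ increases with $I$, is invariant under increasing changes of variable, and satisfies
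\begin{equation}\label{matrix}
[Lf]_I\le|L|\,[f]_I
\end{equation}
for a constant matrix $L$. It is lower semicontinuous under uniform convergence, so $U(I)$ is a Banach space of continuous functions.

\begin{lemma}\label{u-basic}
\
\begin{enumerate}
\item[(a)] If $I$ is divided into intervals $I_i$, then
$[f]_I\le\sum_i[f]_{I_i}$ and $\sum_i[f]_{I_i}^2\le2[f]_I^2$.
\item[(b)] $\frac12\var(f;I)\le[f]_I\le\|f'\|_{L^1(I)}$. If $f\in U(I)$, then $[f]_{[a,b]}$ is continuous in $a$ and $b$.
\item[(c)] Multiplication by $w\in V(I)$ extends from $L^1(I)$ to $DU(I)$, and
$\|wg\|_{DU}\le\|w\|_V\|g\|_{DU}$. In particular $\|f_1f_2\|_U\lesssim\|f_1\|_U\|f_2\|_U$.
\item[(d)] Let $I$ be compact, and let $\Lambda_k$ be polygonal interpolation at $k+1$ equally spaced points, including the endpoints. Then $\|\Lambda_k\|_{U\to U}\le1$, and $\Lambda_kf\to f$ for each $f\in U(I)$.
\end{enumerate}
\end{lemma}

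\begin{proof}
(a) A test step vanishes near $\pm\infty$, so multiplying it by the indicator of an interval does not increase its variation. This gives the first inequality. Now let $w_i$ be test steps on $I_i$, which we may take to vanish at the endpoints. At any two points, at most two of the $w_i$ have a nonzero increment. Hence $w=\sum c_iw_i$ satisfies
\begin{equation}\label{disjoint}
|w(x)-w(x')|^2\le2\sum_ic_i^2|w_i(x)-w_i(x')|^2,
\end{equation}
so $\var(w;\R)^2\le2\sum c_i^2$. The second inequality follows by duality in $\ell^2$.

(b) Testing against constants on $[a,b]$ gives $|f(b)-f(a)|^2\le2[f]_{[a,b]}^2$, and (a) then gives the lower bound. The upper bound holds because test steps are bounded by $1$. By density, $[f]_J\to0$ as $|J|\to0$ when $f\in U$. Continuity follows from monotonicity and (a).

(c) Let $g\in L^1$ and let $\omega$ be a test step. On a compact interval containing the support of $\omega$, approximate $w$ uniformly by step functions $\tilde w$ obtained by sampling $w$. Then $\var(\tilde w^t\omega;\R)\le\|w\|_V$, so $\int\omega\cdot\tilde wg\le\|w\|_V\|g\|_{DU}$, and we pass to the limit. The algebra property follows from (b) and the Leibniz rule.

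(d) Let $x_i$ be the nodes and $w$ a test step. Then $\int w\cdot d\Lambda_kf=\int_0^1\big(\int w^\theta\cdot df\big)d\theta$, where $w^\theta$ equals $w(x_{i-1}+\theta(x_i-x_{i-1}))$ on $[x_{i-1},x_i)$ and vanishes elsewhere. Each $w^\theta$ is a test step, which gives the bound. Convergence is clear for smooth $f$, and these are dense.
\end{proof}

We next compare $U$ with more familiar spaces. Summing along arithmetic progressions of step $h$ shows that
\begin{equation}\label{translate}
\|w(\cdot+h)-w\|_{L^2(\R)}^2\le|h|\var(w;\R)^2.
\end{equation}
Thus test steps are bounded in $\dot B^{1/2}_{2,\infty}$, and by duality and density
\begin{equation}\label{besov}
\dot B^{1/2}_{2,1}\subset U(\R),\qquad \|f\|_{U(\R)}\lesssim\|f\|_{\dot B^{1/2}_{2,1}}.
\end{equation}
By Young's inequality \cite{young}, $[f]_I$ is controlled by the $q$-variation of $f$ for any $q<2$. The polygonal approximations of a continuous function of finite $p$-variation converge in $q$-variation for $q>p$, so such a function lies in $U$ if $p<2$. For Sobolev spaces we need more precise statements. The second is a standard paraproduct estimate.

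\begin{lemma}\label{sobolev}
\
\begin{enumerate}
\item[(a)] Let $1/2<s<1$. Then $H^{s-1}\subset DU(I)$ for compact $I$, and for non-overlapping intervals $I_i$ of length at most $1$,
$$\sum_i|I_i|^{1-2s}\|g\|_{DU(I_i)}^2\lesssim\|g\|_{H^{s-1}}^2.$$
\item[(b)] If $0<\sigma<1/2$, then $\|wg\|_{H^{-\sigma}}\lesssim\sup_{|J|=1}\|w\|_{V(J)}\|g\|_{H^{-\sigma}}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $w=\sum c_iw_i$ be as in \eqref{disjoint}. By \eqref{translate}, $\|w_i(\cdot+h)-w_i\|_2^2\lesssim\min(|h|,|I_i|)$. Hence
$$\|w\|_{H^{1-s}}^2\sim\|w\|_2^2+\int\|w(\cdot+h)-w\|_2^2\,|h|^{2s-3}\,dh\lesssim\sum_ic_i^2|I_i|^{2s-1}.$$
The claim follows by duality for smooth $g$, and then by density.

(b) By duality we may replace $-\sigma$ by $\sigma$. The $H^\sigma$ norm is equivalent to the $\ell^2$ sum of its smooth localizations to unit intervals, so we may assume that $w$ is supported in an interval of bounded length and $\|w\|_{V(\R)}\le1$. By \eqref{translate} its inhomogeneous Littlewood--Paley pieces satisfy $\|w_k\|_2\lesssim2^{-k/2}$. Write $wg=\sum_k(w_{\le k}g_k+w_kg_{<k})$. The $k$th term has frequencies $O(2^k)$, and Bernstein's inequality gives
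$$2^{k\sigma}\|w_{\le k}g_k+w_kg_{<k}\|_2\lesssim\sum_{j\le k}2^{(j-k)(1/2-\sigma)}2^{j\sigma}\|g_j\|_2.$$
The right side has $\ell^2$ norm $O(\|g\|_{H^\sigma})$, which suffices since $\sigma>0$.
\end{proof}

The products in Lemmas \ref{u-basic}(c) and \ref{sobolev}(b) agree when both are defined, as one sees by approximating $g$ in $H^{-\sigma}$ by smooth functions.

We turn to functions on a compact rectangle $Q=I\times J$. Put $U^0=U$ and $U^1=DU$. For $a,b\in\{0,1\}$ let $X^{a,b}(Q)$ be the projective tensor product $U^a(I)\widehat\otimes U^b(J)$. For vector or matrix valued functions we add the norms of the components in an orthonormal basis.

If an element $\phi$ of $X^{0,0}$ vanishes as a function, then $(\Lambda_k\otimes\Lambda_k)\phi=0$ for all $k$, so $\phi=0$ by Lemma \ref{u-basic}(d). Thus $X^{0,0}=X$. Taking primitives, we see in the same way that each $X^{a,b}$ is a space of distributions. Extending periodically and expanding in Fourier series shows that $C^\infty(Q)$ embeds continuously in $X^{a,b}(Q)$, and it is clearly dense.

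\begin{lemma}\label{calculus}
The following operations extend from smooth functions to bounded maps, with bounds independent of the rectangle.
\begin{enumerate}
\item[(a)] The products $X^{a,b}\times X^{a',b'}\to X^{a+a',b+b'}$, when $a+a'\le1$ and $b+b'\le1$.
\item[(b)] The operators $\partial_u:X^{0,b}\to X^{1,b}$ and $\int_{u_0}^u:X^{1,b}\to X^{0,b}$, and the trace $X^{a,0}\to U^a$ on a line $v=v_0$; likewise with $u$ and $v$ exchanged.
\item[(c)] Restriction to a subrectangle, which has norm at most $1$, and the traces $X\to U$, $X^{1,0}\to DU$, $X^{0,1}\to DU$ on a line $u-v=2t$.
\item[(d)] When $Q=I\times I$, the operator $\ii:X^{1,1}\to X$ given by
$$\ii H(u,v)=-\int_v^u\int_v^{u'}H(u',v')\,dv'\,du'.$$
\end{enumerate}
\end{lemma}

\begin{proof}
It is enough to check each bound on products of a function of $u$ and a function of $v$. Then (a)--(c) follow at once from Lemma \ref{u-basic}(b),(c). So does (d), since
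$$\ii\big(\alpha'(u)\beta'(v)\big)=(\alpha(u)-\alpha(v))\beta(v)-k(u)+k(v),\qquad k'=\beta\alpha'.\qedhere$$
\end{proof}

By density, each $\phi\in X(I\times I)$ has Cauchy data $\phi[0]=(f,g)\in\dd(I)$ and obeys d'Alembert's formula
\begin{equation}\label{cauchy}
\phi=\tfrac12(f(u)+f(v))+\tfrac12\int_v^ug+\ii\phi_{uv}.
\end{equation}
Similarly, for $\phi\in X(Q)$ and $c=(u_0,v_0)\in Q$,
\begin{equation}\label{goursat}
\phi(u,v)=\phi(u,v_0)+\phi(u_0,v)-\phi(c)+\int_{u_0}^u\int_{v_0}^v\phi_{uv}.
\end{equation}
Integrating $\phi_v$ along $u=u_0$ and then $\phi_u$ in the $u$ direction, we also obtain
\begin{equation}\label{poincare}
\|\phi-\phi(c)\|_X\sim\|\phi_u\|_{X^{1,0}}+\|\phi_v\|_{X^{0,1}}.
\end{equation}

\begin{lemma}[Cutting and gluing]\label{cut}
\
\begin{enumerate}
\item[(a)] Given $H\in X^{1,0}(I\times J)$ and $\delta>0$, one can divide $I$ into $O(1+\delta^{-2}\|H\|_{X^{1,0}}^2)$ intervals $I_i$ with $\|H\|_{X^{1,0}(I_i\times J)}\le\delta$. The same holds for $X^{0,1}$, dividing $J$.
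\item[(b)] For any partitions of $I$ and $J$ and any $\phi\in X(I\times J)$, we have $\|\phi\|_{X(I\times J)}\lesssim\sum_{i,j}\|\phi\|_{X(I_i\times J_j)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Write $H=\sum f_n'(u)g_n(v)$ with $\sum[f_n]_I\|g_n\|_U\le2\|H\|$, and set $\lambda(I')=\sum[f_n]_{I'}\|g_n\|_U$. This bounds the norm of $H$ on $I'\times J$ and is continuous in the endpoints of $I'$. Going from left to right, choose intervals with $\lambda(I_i)=\delta$ until the remaining interval has $\lambda\le\delta$. Lemma \ref{u-basic}(a) and Minkowski's inequality give $\sum\lambda(I_i)^2\le2\lambda(I)^2$, which bounds the number of steps.

(b) Let $I_i=[x_{i-1},x_i]$, and let $\pi_i:I\to I_i$ be the nearest point map. Define $L_i:U(I_i)\to U(I)$ by $L_1f=f\circ\pi_1$ and $L_if=f\circ\pi_i-f(x_{i-1})$ for $i>1$. These operators have norm at most $2$, and $f=\sum_iL_i(f|_{I_i})$. Apply this identity in each variable.
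\end{proof}

The next lemma is what allows us to dispense with analyticity of the target.

\begin{lemma}[Composition]\label{compose}
Let $\Phi$ be smooth on a Euclidean space, and suppose $\|\phi\|_X,\|\psi\|_X\le B$. Then $\Phi(\phi)\in X$ and
$$\|\Phi(\phi)-\Phi(\psi)\|_X\le C\|\phi-\psi\|_X.$$
Here $C$ depends only on $B$ and on bounds for finitely many derivatives of $\Phi$ on the ball of radius $B+1$. The same holds in $U(I)$, $I$ compact.
\end{lemma}

\begin{proof}
Let $\theta\in X$ be real-valued. As $X$ is an algebra, $e^{i\theta}$ lies in the complexification of $X$. By Lemma \ref{cut}(a) and \eqref{poincare}, there is a grid of $O((1+\|\theta\|_X)^4)$ rectangles on each of which $\theta$ differs from a real constant by $O(1)$ in $X$. On each rectangle the exponential series gives $\|e^{i\theta}\|_X\lesssim1$. By Lemma \ref{cut}(b),
$$\|e^{i\theta}\|_X\lesssim(1+\|\theta\|_X)^4.$$
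Now cut $\Phi$ off outside the ball of radius $B+1$, and write $\Phi(\phi)=\int\hat\Phi(\xi)e^{i\xi\cdot\phi}d\xi$. The integral converges in $X$, and the difference estimate follows from
$$e^{i\xi\cdot\phi}-e^{i\xi\cdot\psi}=i\xi\cdot(\phi-\psi)\int_0^1e^{i\xi\cdot(\psi+\tau(\phi-\psi))}\,d\tau.$$
The statement for $U$ is the case of functions independent of $v$.
\end{proof}

In particular $\phi\mapsto S(\phi)(\phi_u,\phi_v)$ is a continuous map from $X$ to $X^{1,1}$. This gives \eqref{wm} its meaning.

\section{An almost conservation law, and the a priori bound}\label{law-sec}

All wave maps in this section are smooth. We use bounded geometry in the following standard form \cite{eichhorn}. There is $r>0$ such that, for every $p\in\m$, the map $\log_p=\exp_p^{-1}$ is a chart on the geodesic ball $B(p,3r)$. In this chart the metric, its inverse, and each of their derivatives are bounded uniformly in $p$. Consequently the metric is Euclidean up to $O(|y|^2)$, and the Christoffel symbols $\Gamma_p(y)$ have uniformly bounded derivatives and satisfy $\Gamma_p(0)=0$. We cut $\Gamma_p$ off smoothly outside $|y|\le2r$. In this chart the wave map equation is
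\begin{equation}\label{normal}
y_{uv}=-\Gamma_p(y)(y_u,y_v).
\end{equation}

\begin{definition}
The \emph{size} of a smooth curve $\gamma:[a,b]\to\m$ is
$$\ell(\gamma)=[\log_{\gamma(a)}\gamma]_{[a,b]},$$
computed with the inner product of $T_{\gamma(a)}\m$. If $\gamma$ leaves $B(\gamma(a),r)$ we set $\ell(\gamma)=\infty$.
\end{definition}

A curve stays within distance $2\ell(\gamma)$ of its initial point, by Lemma \ref{u-basic}(b). Moving the centre of the chart affects the size only at third order:

\begin{lemma}\label{centre}
Let $\eta>0$ be sufficiently small. Suppose that the point $q$ and the curve $\gamma:J\to\m$ lie within distance $\eta$ of $p$, and that $[\log_p\gamma]_J\le\eta$. Then
$$[\log_q\gamma]_J\le[\log_p\gamma]_J+C\eta^3.$$
\end{lemma}

\begin{proof}
The transition map $\tau=\log_q\circ\exp_p$ sends $\{|y|\le\eta\}$ into $\{|y|\le2\eta\}$. It is an isometry between two metrics which are Euclidean up to $O(\eta^2)$, so $|D\tau|\le1+C\eta^2$ there. The transformation law
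$$D^2\tau(\xi,\zeta)=D\tau\,\Gamma_p(\xi,\zeta)-\Gamma_q(\tau)(D\tau\,\xi,D\tau\,\zeta)$$
then gives $|D^2\tau|\lesssim\eta$. With $y=\log_p\gamma$ we have $\|y\|_V\lesssim\eta$, and therefore $\|D\tau(y)-D\tau(0)\|_V\lesssim\eta^2$. Now apply \eqref{matrix} and Lemma \ref{u-basic}(c) to
$$(\log_q\gamma)'=D\tau(0)y'+(D\tau(y)-D\tau(0))y'.\qedhere$$
\end{proof}

By the size of a side of a rectangle we mean the size of the restriction of $\phi$ to it, parametrized by increasing $u$ or $v$. The following lemma is our substitute for \eqref{pohl}.

\begin{lemma}[Almost conservation of size]\label{cell}
There are $\eps_0,C_0>0$, depending only on $\m$, with the following property. Let $\phi$ be a wave map on a rectangle $Q$, let $c$ be a corner of $Q$, and put $p=\phi(c)$ and $y=\log_p\phi$. Let $\eps\le\eps_0$, and assume either
\begin{enumerate}
\item[(A)] the two sides through $c$ have size at most $\eps$; or
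\item[(B)] $Q=J\times J$, $c$ is on the diagonal, $\phi$ maps the diagonal into $B(p,r)$, and $\|y[0]\|_{\dd(J)}\le\eps$.
\end{enumerate}
Let $y^0$ be the free wave which agrees with $y$ on the two sides through $c$ in case (A), and has the same Cauchy data as $y$ in case (B). Then $\phi(Q)\subset B(p,r)$ and
\begin{equation}\label{cubic}
\|y\|_{X(Q)}\le C_0\eps,\qquad\|y-y^0\|_{X(Q)}\le C_0\eps^3.
\end{equation}
In case (A), if $\gamma$ is a side through $c$ and $\gamma^*$ is the opposite side, then
\begin{equation}\label{law}
\ell(\gamma^*)\le\ell(\gamma)+C_0\eps^3.
\end{equation}
In case (B), every side has size at most $C_0\eps$.
\end{lemma}

\begin{proof}
In case (A), use Lemma \ref{centre} with $\eta=2\eps$ to move the centre from the initial point of $\gamma$ to $p$. This gives
\begin{equation}\label{incoming}
[\log_p\gamma]\le\ell(\gamma)+C\eps^3.
\end{equation}
So in both cases $\|y^0\|_{X(Q)}\lesssim\eps$.

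For $0<\theta\le1$ let $Q_\theta=c+\theta(Q-c)$. As long as $\phi(Q_\theta)\subset B(p,r)$, set $M(\theta)=\|y\|_{X(Q_\theta)}$. By invariance under changes of variable, $M(\theta)$ is the $X(Q)$ norm of the smooth function $y(c+\theta(\cdot-c))$. Hence $M$ is continuous and $M(0+)=0$. Since $\Gamma_p(0)=0$, Lemma \ref{compose} gives $\|\Gamma_p(y)\|_{X(Q_\theta)}\lesssim M(\theta)$ when $M(\theta)\le1$. For such $\theta$, equation \eqref{normal}, Lemma \ref{calculus}, and \eqref{goursat} or \eqref{cauchy} yield
$$\|y-y^0\|_{X(Q_\theta)}\le C_1M(\theta)^3,\qquad M(\theta)\le C_1\eps+C_1M(\theta)^3.$$
Also $\sup_{Q_\theta}|y|\le M(\theta)$. If $\eps_0$ is small, a continuity argument shows that $M(\theta)\le2C_1\eps<r$ up to $\theta=1$. This proves \eqref{cubic}.

In case (A), the restrictions of $y^0$ to opposite sides differ by a constant. Hence $[\log_p\gamma^*]\le[\log_p\gamma]+C\eps^3$. Combine this with \eqref{incoming}, and use Lemma \ref{centre} with $\eta=C\eps$ to move the centre to the initial point of $\gamma^*$. This gives \eqref{law}. In case (B), the bound on the sides follows from \eqref{cubic} and Lemma \ref{centre}.
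\end{proof}

A partition of $I$ into intervals $I_i=[x_{i-1},x_i]$, $1\le i\le N$, divides $I\times I$ into \emph{cells} $Q_{ij}=I_i\times I_j$. We mark in each cell the corner
$$c_{ii}=(x_{i-1},x_{i-1}),\qquad c_{ij}=(x_{i-1},x_j)\ \ (i>j),\qquad c_{ij}=(x_i,x_{j-1})\ \ (i<j).$$
When $i\ne j$, each of the two sides through $c_{ij}$ is shared with a cell for which $|i-j|$ is smaller by one. For data $(f,g)$ we write
$$\rho(J)=[f]_J+\|g\|_{DU(J)}.$$

\begin{proposition}[A priori bound]\label{apriori}
For each compact $K\subset\m$ there is $\kappa(K)\in(0,1]$ such that the following holds. Let $\phi$ be a smooth wave map on $I\times I$ with $f(I)\subset K$. Suppose that $I$ is divided into $N$ intervals with
\begin{equation}\label{hyp}
\rho(I_i)\le\eps\quad\text{for all }i,\qquad N\eps^2\le\kappa(K).
\end{equation}
Then $\|\phi\|_{X(I\times I)}\le C(K,N)$. If $\m$ is compact and $K=\m$, then also
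\begin{equation}\label{small-cells}
\|\phi-\phi(c_{ij})\|_{X(Q_{ij})}\lesssim\eps\quad\text{for all }i,j,
\end{equation}
with a constant independent of $N$.
\end{proposition}

\begin{proof}
Note that $\eps\le\kappa^{1/2}$ is as small as we wish. We begin on the diagonal. Let $\pi$ be the nearest point projection onto $\m$. For $p\in K$ the maps $L_p=\log_p\circ\pi$ are defined, and bounded in $C^2$, on Euclidean balls about $p$ of a fixed radius. For $p=f(x_{i-1})$ the set $f(I_i)$ lies within Euclidean distance $2\eps$ of $p$, and the coordinates $y=\log_p\phi$ satisfy $y_x=dL_p(f)f'$ and $y_t=dL_p(f)g$ at $t=0$. By Lemma \ref{u-basic}, $\|y[0]\|_{\dd(I_i)}\le C(K)\eps$. By case (B) of Lemma \ref{cell}, the sides of the diagonal cells have size at most $\eps_1=C_K\eps$, for some $C_K$ depending only on $K$.

Choose $\kappa$ so small that $2\eps_1\le\eps_0$ and $8C_0N\eps_1^2\le1$. We claim that every side of $Q_{ij}$ has size at most
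$$\eps_1+|i-j|\,C_0(2\eps_1)^3,$$
a quantity which is at most $2\eps_1$. We have shown this for $i=j$. If it holds when $|i-j|=k-1$, then case (A) of Lemma \ref{cell} applies, with $2\eps_1$ in place of $\eps$, at the marked corner of each cell with $|i-j|=k$. Then \eqref{law} gives the claim for that cell.

Thus \eqref{cubic} gives $\|\log_{\phi(c_{ij})}\phi\|_{X(Q_{ij})}\le C(K)\eps$ on every cell. In particular $\phi$ stays within geodesic distance $C(K)N$ of $K$. By completeness, its range lies in a compact set depending only on $K$ and $N$. Applying Lemma \ref{compose} to $\exp_p$, for $p$ in this set, we obtain $\|\phi-\phi(c_{ij})\|_{X(Q_{ij})}\le C(K,N)\eps$. The constant is independent of $N$ if $\m$ is compact. Lemma \ref{cut}(b) finishes the proof.
\end{proof}

\section{Global existence and scattering in the critical space}\label{critical-sec}

In this section we prove Theorem \ref{critical}.

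\subsection{Uniqueness and stability}

\begin{lemma}\label{stable}
If $\phi$ and $\tilde\phi$ are solutions on $I\times I$ with $X$ norms at most $B$, then
$$\|\phi-\tilde\phi\|_{X(I\times I)}\le C(B)\|\phi[0]-\tilde\phi[0]\|_{\dd(I)}.$$
\end{lemma}

\begin{proof}
Let $0<\delta\le1$. Apply Lemma \ref{cut}(a) to $\phi_u,\phi_v,\tilde\phi_u,\tilde\phi_v$ and take the common refinement. This gives a partition of $I$ into $O(1+B^2\delta^{-2})$ intervals, such that these four derivatives have norm at most $\delta$ on each cell. The difference $z=\phi-\tilde\phi$ satisfies
$$z_{uv}=(S(\phi)-S(\tilde\phi))(\phi_u,\phi_v)+S(\tilde\phi)(z_u,\phi_v)+S(\tilde\phi)(\tilde\phi_u,z_v),$$
so that $\|z_{uv}\|_{X^{1,1}(Q_{ij})}\le C(B)\delta\|z\|_{X(Q_{ij})}$. Fix $\delta=\delta(B)$ so that this term can be absorbed in \eqref{cauchy} and \eqref{goursat}. On a diagonal cell we get $\|z\|_X\lesssim\|z[0]\|_{\dd(I)}$. On any other cell, $\|z\|_X$ is bounded by a constant times the sum of its norms on the two neighbouring cells nearer the diagonal. We conclude by induction on $|i-j|$ and Lemma \ref{cut}(b).
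\end{proof}

\subsection{Existence for large data}

Lemma \ref{u-basic}(a) by itself only produces partitions for which $N\eps^2$ is bounded. Because functions with integrable derivative are dense, one can do better.

\begin{lemma}\label{partition}
Let $I$ be compact, $(f,g)\in\dd(I)$ and $\kappa>0$. For all sufficiently small $\eps$ there is a partition of $I$ into $N$ intervals with $\rho(I_i)\le\eps/2$ and $N\eps^2\le\kappa$.
\end{lemma}

\begin{proof}
Choose the intervals from left to right, with $\rho(I_i)=\eps/2$ for all but the last. Split the data into a smooth part and a remainder of norm at most $\delta$. Correspondingly $\rho\le\rho_1+\rho_2$, where $\sum\rho_1(I_i)\le L=L(\delta)$ and $\sum\rho_2(I_i)^2\le4\delta^2$ by Lemma \ref{u-basic}. On each interval but the last, $\rho_1$ or $\rho_2$ is at least $\eps/4$. Hence
$$N\eps^2\le\eps^2+4L\eps+64\delta^2.$$
Choose first $\delta$ and then $\eps$ small.
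\end{proof}

Smooth admissible data are dense among the admissible data in $\dd(I)$. Indeed, if $(\tilde f_n,\tilde g_n)$ are smooth and converge to an admissible pair $(f,g)$, then so do $f_n=\pi(\tilde f_n)$ and $g_n=\Pi(f_n)\tilde g_n$, by Lemmas \ref{compose} and \ref{u-basic}(c). Such data extend to smooth admissible data on $\R$, and so have smooth solutions on $I\times I$.

Now let $(f,g)\in\dd(I)$ be admissible, and let $K$ be the set of points of $\m$ within Euclidean distance $1$ of $f(I)$. Take $\eps$ and a partition from Lemma \ref{partition}, with $\kappa=\kappa(K)$. All admissible data in the open ball of radius $\eps/2$ about $(f,g)$ have range in $K$ and satisfy \eqref{hyp} for this one partition. By Proposition \ref{apriori}, the solutions with smooth data in the ball are bounded in $X(I\times I)$. By Lemma \ref{stable} they are a Lipschitz function of their data. The solution map therefore extends to a Lipschitz map on all admissible data in the ball. The limits are $\m$-valued, and solve \eqref{wm} by Lemmas \ref{calculus} and \ref{compose}. Uniqueness follows from Lemma \ref{stable}. This proves Theorem \ref{critical}(i).

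By uniqueness, solutions on different squares agree where both are defined. So admissible data which lie in $\dd(I)$ for all compact $I$ have a unique global solution.

\subsection{Parallel transport}

We write $F'=\frac12(f'+g)$ and $G'=\frac12(f'-g)$ for the initial values of $\phi_u$ and $\phi_v$.

\begin{proposition}\label{transport}
To each solution $\phi$ on $I\times I$ one can associate functions $P,W\in X(I\times I)$, with values in the orthogonal group $O(m)$, such that
\begin{equation}\label{rep}
\phi_u=P(u,v)F'(u),\qquad\phi_v=W(u,v)G'(v).
\end{equation}
They are compatible with restriction to smaller squares. For solutions of $X$ norm at most $B$ we have
$$\|P\|_X\le C(B),\qquad\|P-\tilde P\|_X\le C(B)\|\phi-\tilde\phi\|_X,$$
and likewise for $W$.
\end{proposition}

\begin{proof}
By Theorem \ref{critical}(i) it is enough to treat smooth solutions, since the Lipschitz bound then defines $P$ and $W$ in general by continuity. By symmetry we consider only $P$.

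Write $\Pi$ for $\Pi(\phi)$. The equation says that $\phi_{uv}=\Pi_v\phi_u$. Differentiating $\Pi^2=\Pi$ gives $\Pi\Pi_v\Pi=0$, and so
$$\phi_{uv}=\Omega\phi_u,\qquad\Omega=\Pi_v\Pi-\Pi\Pi_v.$$
The matrix $\Omega$ is antisymmetric. It is linear in $\phi_v$ with coefficients smooth in $\phi$, so $\|\Omega\|_{X^{0,1}}\le C(B)$ and $\|\Omega-\tilde\Omega\|_{X^{0,1}}\le C(B)\|\phi-\tilde\phi\|_X$. Let $x_0$ be the left endpoint of $I$, and define orthogonal matrices by
\begin{equation}\label{e-def}
E_v=\Omega E,\quad E(u,x_0)=\Id,\qquad P(u,v)=E(u,v)E(u,u)^t.
\end{equation}
Then $P_v=\Omega P$ and $P(u,u)=\Id$. Hence $P$ does not depend on $I$, and \eqref{rep} holds.

For the bounds, we claim that a smooth solution of $Z_v=\Omega Z+H$ satisfies
$$\|Z\|_X\le C(B)\big(\|Z(\cdot,x_0)\|_U+\|H\|_{X^{0,1}}\big).$$
By Lemma \ref{cut}(a), the square is a union of $C(B)$ strips $I\times[a,b]$ on which $\|\Omega\|_{X^{0,1}}$ is less than a small absolute constant. On such a strip we integrate in $v$ and absorb $\Omega Z$, obtaining $\|Z\|_X\lesssim\|Z(\cdot,a)\|_U+\|H\|_{X^{0,1}}$. Iterating and gluing proves the claim. Apply it to $E$, and then to $E-\tilde E$ with $H=(\Omega-\tilde\Omega)\tilde E$. The bounds on $P$ follow from Lemma \ref{calculus}.
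\end{proof}

For a global solution put $P_t(u)=P(u,u-2t)$ and $W_t(v)=W(v+2t,v)$. Taking traces in \eqref{rep} gives
\begin{equation}\label{slice}
\phi_u(x,t)=(P_tF')(x+t),\qquad\phi_v(x,t)=(W_tG')(x-t).
\end{equation}
We will use this together with the following observation.

\begin{lemma}\label{strong}
Let $Y$ be $DU(\R)$ or $H^{s-1}$, $1/2<s<1$. Suppose that $w_n$ and $w$ are $O(m)$-valued and uniformly bounded as multipliers on $Y$, and that $w_n\to w$ pointwise. Then $w_ng\to wg$ in $Y$ for each $g\in Y$.
\end{lemma}

\begin{proof}
For $g$ in the dense subspace $C_c^\infty$, dominated convergence gives convergence in $L^1\cap L^2$, which embeds in $Y$.
\end{proof}

Translations are isometries of $Y$, and are strongly continuous for the same reason.

\subsection{Scattering}\label{scatter-sec}

Let $(f,g)\in\dd(\R)$ be admissible, and let $I_0=[-\pi/2,\pi/2]$. Composing $f$, and a primitive of $g$, with the tangent function gives admissible data in $\dd(I_0)$. This correspondence is an isometry. Let $\phi^\sharp,P^\sharp,W^\sharp\in X(I_0\times I_0)$ be the associated solution and transport matrices. Then
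$$(\phi,P,W)(u,v)=(\phi^\sharp,P^\sharp,W^\sharp)(\arctan u,\arctan v).$$
For smooth data on $I_0$ this is the conformal invariance of the equations, and the general case follows by continuity.

Expanding $P^\sharp$ and $W^\sharp$ as sums of products and using Lemma \ref{u-basic}(b), we find
\begin{equation}\label{uniform}
\sup_t\big(\|P_t\|_{V(\R)}+\|W_t\|_{V(\R)}\big)\lesssim\|P^\sharp\|_X+\|W^\sharp\|_X<\infty.
\end{equation}
The same estimate applies to differences. So $P_t,W_t\in V(\R)$ are locally Lipschitz functions of the data, uniformly in $t$. Moreover $P^\sharp$ and $W^\sharp$ are continuous on the closed square. Hence $P_t$ and $W_t$ are pointwise continuous in $t$, and have pointwise limits $P_{\pm\infty},W_{\pm\infty}\in V(\R)$ as $t\to\pm\infty$. Similarly $\phi(x,t)\to f(-\infty)$ as $x\to-\infty$, for each $t$.

By \eqref{slice} and Lemmas \ref{u-basic}(c) and \ref{strong}, $\nabla_{x,t}\phi$ lies in $C_b(\R;DU(\R))$ and is a locally Lipschitz function of the data. Let $\phi^\pm$ be the free waves which tend to $f(-\infty)$ as $x\to-\infty$ and satisfy
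$$\phi^\pm_u=(P_{\pm\infty}F')(u),\qquad\phi_v^\pm=(W_{\pm\infty}G')(v).$$
By Lemma \ref{strong}, $\nabla_{x,t}(\phi-\phi^\pm)(t)\to0$ in $DU(\R)$ as $t\to\pm\infty$. Since $\|\psi\|_{U(\R)}\lesssim|\psi(-\infty)|+\|\psi'\|_{DU(\R)}$, Theorem \ref{critical}(ii) follows. \qed

\section{Proof of Theorem \ref{main}}\label{main-sec}

Fix $1/2<s<1$ and $T\ge1$, and consider admissible data of $H^s\times H^{s-1}$ norm at most $A$. By Lemma \ref{sobolev}(a) they lie in $\dd(I)$ for all compact $I$, so there is a unique global solution. By Sobolev embedding there is a compact $K\subset\m$, depending only on $A$, which contains every point of $\m$ within Euclidean distance $1$ of $f(\R)$. If $\m$ is compact we take $K=\m$.

\subsection{Choice of partition}

Let $I$ be any interval of length $5T$. Set $\eps^2=\mu/T$, where $\mu=\mu(A)$ is a small constant. Divide $I$ from left to right into intervals $I_i$, each as long as possible subject to $|I_i|\le1$ and $\rho(I_i)\le\eps/2$. Every interval but the last has either $|I_i|=1$ or $\rho(I_i)=\eps/2$. By Lemma \ref{sobolev}(a), the numbers $a_i=|I_i|^{1/2-s}\rho(I_i)$ satisfy $\sum a_i^2\lesssim A^2$.

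For an interval $J\subset I$ with $|J|\ge1$, let $n(J)$ be the number of the $I_i$ which meet $J$. Their total length is at most $3|J|$. Summing over them and using H\"older's inequality,
$$\sum\rho(I_i)^{1/s}=\sum a_i^{1/s}|I_i|^{1-\frac1{2s}}\lesssim A^{1/s}|J|^{1-\frac1{2s}}.$$
Consequently
$$n(J)\lesssim|J|+(A/\eps)^{1/s}|J|^{1-\frac1{2s}}.$$
Taking $J=I$ gives $N\eps^2\lesssim\mu+A^{1/s}\mu^{1-\frac1{2s}}$. Since $s>1/2$, we can fix $\mu$ so that
\begin{equation}\label{count}
N\eps^2\le\kappa(K),\qquad N\le C(A)T,\qquad n(J)\le C(A)T^{\frac1{2s}}\ \text{ when }|J|=1.
\end{equation}
All smooth admissible data sufficiently close to $(f,g)$ in $\dd(I)$ now satisfy \eqref{hyp}. Passing to the limit in Proposition \ref{apriori}, we obtain $\|\phi\|_{X(I\times I)}\le C(A,T)$, wherever $I$ is located.

\subsection{Well-posedness and scattering}

Given a unit interval $J$, take $I$ concentric with $J$. It contains $J$ and $J\pm2t$ for all $|t|\le T$. So for two sets of data of norm at most $A$, Lemma \ref{stable} and Proposition \ref{transport} give
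\begin{align*}
\|P_t\|_{V(J)}&\le C(A,T),\\
\|P_t-\tilde P_t\|_{V(J)}&\le C(A,T)\|(f-\tilde f,g-\tilde g)\|_{H^s\times H^{s-1}},
\end{align*}
uniformly in $J$ and $|t|\le T$. The same holds for $W_t$. By \eqref{slice} and Lemmas \ref{sobolev}(b) and \ref{strong}, $\nabla_{x,t}\phi$ lies in $C([-T,T];H^{s-1})$ and is a Lipschitz function of the data. The corresponding statement for $\phi$ in $H^s$ follows, because $\phi(t)=f+\int_0^t\phi_t$ and $\|\psi\|_{H^s}\sim\|\psi\|_{H^{s-1}}+\|\psi'\|_{H^{s-1}}$.

If the data also lie in $\dd(\R)$, then \eqref{uniform} and Lemma \ref{sobolev}(b) show that $P_t$ and $W_t$ are bounded on $H^{s-1}$ uniformly in $t\in\R$. Part (ii) now follows from Lemma \ref{strong}, with the free waves of Section \ref{scatter-sec}.

\subsection{Growth of the norm}

Let $\m$ be compact. We claim that, after decreasing $\mu$ if necessary,
\begin{equation}\label{p-growth}
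\|P_t\|_{V(J)}\le C(A)T^{\frac1{4s}}\qquad\text{for }|J|=1,\ |t|\le T.
\end{equation}
Take $I$ and its partition as above. By approximation in $\dd(I)$, we may assume that $\phi$ is smooth and satisfies \eqref{hyp} for this partition.

By \eqref{small-cells}, on each cell $\|\phi\|_X\lesssim1$ and $\|\phi_u\|_{X^{1,0}}+\|\phi_v\|_{X^{0,1}}\lesssim\eps$. The equation then gives $\|\phi_{uv}\|_{X^{1,1}}\lesssim\eps^2$. Each term of $\Omega_u$ contains either $\phi_{uv}$ or a product of $\phi_u$ and $\phi_v$. Therefore
$$\|\Omega\|_{X^{0,1}(Q_{ij})}\lesssim\eps,\qquad\|\Omega_u\|_{X^{1,1}(Q_{ij})}\lesssim\eps^2.$$
Let $E_j$ solve $\partial_vE_j=\Omega E_j$ with $E_j(u,x_{j-1})=\Id$. As $\eps$ is small, $\|E_j\|_{X(Q_{ij})}\lesssim1$. From
$$\partial_uE_j=\int_{x_{j-1}}^v(\Omega_uE_j+\Omega\,\partial_uE_j)$$
we then get $\|\partial_uE_j\|_{X^{1,0}(Q_{ij})}\lesssim\eps^2$. In particular $\var(E_j(\cdot,x_j);I_i)\lesssim\eps^2$.

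On $Q_{ij}$ the matrix $E$ of \eqref{e-def} factors as
$$E(u,v)=E_j(u,v)E_{j-1}(u,x_{j-1})\cdots E_1(u,x_1).$$
For a product of orthogonal matrices, $\var$ is at most the sum of its values on the factors. So along the part of a line $u-v=2t$ that lies in one cell, we have $\var E\lesssim1+N\eps^2\lesssim1$.

The segment $\{(u,u-2t):u\in J\}$ splits into at most $n(J)+n(J-2t)$ such parts. In a sum defining $\var^2$, the increments within one part contribute $O(1)$. Each remaining increment straddles a division point and is at most $2$. Hence
$$\var\big(u\mapsto E(u,u-2t);J\big)^2\lesssim n(J)+n(J-2t).$$
This applies also when $t=0$. Since $P_t(u)=E(u,u-2t)E(u,u)^t$, the claim \eqref{p-growth} follows from \eqref{count}.

Let $1-s<\sigma<1/2$. Multiplication by $P_t$ is an isometry of $L^2$, and by \eqref{p-growth} and Lemma \ref{sobolev}(b) it has norm at most $C(A,\sigma)T^{1/(4s)}$ on $H^{-\sigma}$. By interpolation its norm on $H^{s-1}$ is at most $C(A,\sigma)T^{\frac{1-s}{4s\sigma}}$. The same holds for $W_t$. Taking $\sigma$ close to $1/2$ and using \eqref{slice}, we obtain \eqref{growth}. \qed

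\section{A negative result}\label{negative-sec}

We now prove Theorem \ref{negative}. The idea is that a left-moving wave of very small amplitude can still enclose a definite area, and the resulting holonomy rotates a right-moving wave which crosses it.

By scaling we may take $T=1$. Choose $p\in\m$ and $e_1,e_2,e_3\in T_p\m$ with $R(e_1,e_2)e_3\ne0$, where $R$ is the curvature tensor. Let $\Gamma^1(y)$ be the linear part of $\Gamma_p(y)$. Since $\Gamma_p(0)=0$, the coordinate formula for the curvature reads
\begin{equation}\label{curv}
\Gamma^1(e_1)(e_2,e_3)-\Gamma^1(e_2)(e_1,e_3)=R(e_1,e_2)e_3.
\end{equation}

Take $\chi\in C_c^\infty(0,\frac12)$ with $\int\chi^2=2$, and $b\in C_c^\infty(-1,0)$ equal to $1$ on $[-\frac23,-\frac13]$. For a small $\eta>0$, to be fixed independently of $n$, set
$$\gamma_n(x)=\eta n^{-1/2}\chi(x)\big(\cos(nx)e_1+\sin(nx)e_2\big),\qquad\beta(x)=\eta b(x)e_3.$$
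On $I=[-1,1]$, define $(f_n,g_n)$ and $(f,g)$ in normal coordinates at $p$ to be $(\gamma_n+\beta,\gamma_n'-\beta')$ and $(\beta,-\beta')$ respectively. Outside $I$ extend them all in the same way to smooth, compactly supported, admissible data.

The function $f_n-f=\exp_p\gamma_n-p$ is supported in $(0,\frac12)$. It is $O(n^{-1/2})$, its derivative is $O(n^{1/2})$, and $g_n-g=(f_n-f)'$. By interpolation, the data converge in $H^s\times H^{s-1}$ and $C^s\times C^{s-1}$ for $0<s<1/2$. On $I\times I$ the solution with the limiting data is $\phi=\exp_p\beta(v)$.

By \eqref{besov}, $\|\gamma_n\|_U\lesssim\|\gamma_n\|_2^{1/2}\|\gamma_n'\|_2^{1/2}\lesssim\eta$. So case (B) of Lemma \ref{cell} applies to $\phi_n$ on $I\times I$, uniformly in $n$, with free wave $y_n^0=\gamma_n(u)+\beta(v)$. Let $y_n=\log_p\phi_n$. Taylor's formula and Lemma \ref{compose} give $\|\Gamma_p(y_n)-\Gamma^1(y_n)\|_X\lesssim\eta^2$. Inserting this and \eqref{cubic} in \eqref{normal} and \eqref{cauchy}, we find that in $X$, and hence uniformly,
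$$y_n=y_n^0-\ii\Big[\Gamma^1\big(\gamma_n(u)+\beta(v)\big)\big(\gamma_n'(u),\beta'(v)\big)\Big]+O(\eta^4).$$

We evaluate this on the rectangle $\mathcal O=(\frac12,1)\times(-\frac23,-\frac13)$, which lies in $\{0<t<1\}$. There $y_n^0=\eta e_3$, and because of the supports $\ii$ acts as $\int_0^{1/2}du'\int_0^vdv'$. The term containing $\Gamma^1(\beta)$ vanishes, since $\int\gamma_n'=0$. Thus
$$y_n=\eta e_3-\eta\int\Gamma^1(\gamma_n)(\gamma_n',e_3)\,du'+O(\eta^4)\qquad\text{on }\mathcal O.$$
As $n\to\infty$ we have $\int\gamma_n\otimes\gamma_n'\to\eta^2(e_1\otimes e_2-e_2\otimes e_1)$. So by \eqref{curv},
$$y_n=\eta e_3-\eta^3R(e_1,e_2)e_3+O(\eta^4)+o(1)\qquad\text{on }\mathcal O.$$
By \eqref{pohl}, each $\phi_n$ is constant on $\mathcal O$. If $\eta$ is small enough, then for large $n$ these constants stay a positive distance from $\exp_p(\eta e_3)$, which is the value of $\phi$ on $\mathcal O$. Hence $\phi_n$ does not converge to $\phi$ in the sense of distributions. \qed

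\end{document}
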